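\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Capacity of outer boundaries and continuous graphs]{Lipschitz harmonic capacity\\ of outer boundaries and continuous graphs}
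\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz harmonic capacity of a compact subset of $\R^n$ is comparable to that of its outer boundary, and that the two need not be equal. We also solve a problem of Volberg: the capacity of the graph of a continuous function on the unit cube is bounded below by a dimensional constant.

The positive results follow from an inequality valid in every codimension. The capacity associated with the $d$-dimensional Riesz kernel dominates the probability that the boundary of a random $(n-d)$-simplex is linked with the set. As a corollary, compact sets of zero capacity have topological dimension less than $d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about lower bounds for capacity which come from topology alone. Throughout, $1\le d<n$ are integers, $m=n-d$, and $\kk(x)=x/|x|^{d+1}$ is the $d$-dimensional Riesz kernel in $\R^n$.

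\begin{definition}
For a compact set $E\subset\R^n$ let
\[
\Gamma_{n,d}(E)=\sup|\langle S,1\rangle|,
\]
where $S$ ranges over the real distributions supported on $E$ with $\|\kk*S\|_\infty\le1$. The \emph{Lipschitz harmonic capacity} of $E$ is
\[
\kappa(E)=\sup|\langle \Delta f,1\rangle|,
\]
where $f$ ranges over the $1$-Lipschitz functions $\R^n\to\R$ which are harmonic off $E$ and satisfy $\nabla f(\infty)=0$.
\end{definition}

The capacity $\kappa$ is a constant multiple of $\Gamma_{n,n-1}$. It was introduced by Paramonov \cite{Pa}, and its null sets are the removable sets for Lipschitz harmonic functions. In the plane it is comparable to the analytic capacity $\gamma$, by a theorem of Tolsa \cite{To03}.

D\k{a}browski and Villa \cite{DV} found a way to bound $\Gamma_{n,d}(E)$ from below when $\cH^d(E)$ may be infinite. They replace $E$ by $d$-dimensional polyhedra adapted to a variable scale, show that these polyhedra inherit plenty of big projections (PBP) from $E$, and apply a theorem of Orponen \cite{Or}. We carry out this plan with a topological property in place of PBP. Given a set $E$ which is linked with many cycles, we
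\begin{itemize}
\item use a capacitary potential of $E$ to select a scale at each point,
\item replace $E$, at these scales, by a polyhedron of bounded area which inherits the linking,
\item show that a big piece of the polyhedron lies in a set with PBP.
\end{itemize}
The doubling Frostman measure which selects the scales in \cite{DV} is not available here, because our sets need not be lower content regular. The potential takes its place.

\subsection{The outer boundary and Volberg's problem}

The \emph{outer boundary} $\partial_oK$ of a compact set $K$ is the boundary of the unbounded component of $\R^n\setminus K$. Two basic facts about analytic capacity are that $\gamma(K)=\gamma(\partial_oK)$, and that $\gamma(K)\ge\diam(K)/4$ if $K$ is connected. The first holds because a bounded analytic function may be extended by zero to the other components. The second comes from conformal mapping. Neither argument applies to Lipschitz harmonic functions. In particular, the harmonic extension of Lipschitz boundary values need not be Lipschitz.

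This leaves two questions for $n\ge3$. Does $\kappa(\partial_oK)$ control $\kappa(K)$? And is the capacity of the graph of a continuous function on a cube bounded below in terms of the cube? The second question was posed by Volberg, see \cite{MMT}. Mas, Melnikov and Tolsa \cite{MMT} announced the identity $\kappa(K)=\kappa(\partial_oK)$ and a solution of Volberg's problem. They later reported a serious error in their arguments, which they were not able to fix \cite{MMTe}. We know of no subsequent proof of either statement, and nothing from \cite{MMT} is used below.

We answer the first question as follows.

\begin{theorem}\label{t:boundary}
For every compact set $K\subset\R^n$, $n\ge2$,
\[
\kappa(\partial_oK)\le\kappa(K)\le C(n)\,\kappa(\partial_oK).
\]
\end{theorem}

\begin{theorem}\label{t:example}
For every $n\ge2$ there is a star-shaped compact set $K\subset\R^n$ with $\kappa(\partial_oK)<\kappa(K)$.
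\end{theorem}

The answer to Volberg's question is positive, and it remains so in higher codimension.

\begin{theorem}\label{t:graph}
Let $f:[0,L]^d\to\R^m$ be continuous, and let $G\subset\R^n$ be its graph. Then
\[
\Gamma_{n,d}(G)\ge c(n)L^d.
\]
In particular, $\kappa(G)\gtrsim L^{n-1}$ if $f$ is real valued.
\end{theorem}

\begin{remark}
Lipschitz graphs were treated by Mattila and Paramonov \cite{MP}. For separating sets of finite $\cH^d$-measure one can use the big pieces of Lipschitz graphs found by Jones, Katz and Vargas \cite{JKV}; see David and Semmes \cite{DS00} for higher codimension. The resulting bounds degenerate as the measure grows. The results of \cite{DV} allow infinite measure, but require PBP, which fails for a graph with thin spikes when $d\ge2$. Finally, D\k{a}browski and Tolsa \cite{DT} characterized $\kappa(E)$ in terms of measures on $E$ with bounded Jones--Wolff potential. To apply their theorem one still has to find such a measure.
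\end{remark}

\subsection{Capacity and linking}

We use reduced homology with integer coefficients.

\begin{definition}
An $(m-1)$-cycle $z$ is \emph{linked} with a closed set $E\subset\R^n$ if it is not the boundary of a chain in $\R^n\setminus E$. This includes the case when $z$ meets $E$. For a cube $Q$, let $D$ be the $m$-simplex whose vertices are independent and uniformly distributed in $Q$, and put
\[
p_E(Q)=\Prob(\partial D\text{ is linked with }E).
\]
\end{definition}

Our main estimate is the following.

\begin{theorem}\label{t:main}
For every closed set $E\subset\R^n$ and every cube $Q$,
\begin{equation}\label{e:main}
p_E(Q)\,\ell(Q)^d\le C(n)\,\Gamma_{n,d}(E\cap5Q).
\end{equation}
\end{theorem}

If $m=1$, then $p_E(Q)$ is the probability that two random points of $Q$ cannot be joined in $\R^n\setminus E$. So \eqref{e:main} is a relative isoperimetric inequality with capacity in place of perimeter: for every open set $U$,
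\[
\min(|Q\cap U|,|Q\setminus U|)\lesssim \ell(Q)\,\kappa(\partial U\cap5Q).
\]
There is also a version for a single cycle, from which Theorem \ref{t:graph} follows.

\begin{theorem}\label{t:link}
Let $E\subset\R^n$ be closed, let $O$ be open and convex, and let $z$ be an $(m-1)$-cycle in $O\setminus E$ which does not bound in $O\setminus E$. Suppose that $z$ is at distance at least $r>0$ from $E\cup(\R^n\setminus O)$. Then there is a cube $Q\subset O$ with $\ell(Q)\le r$ and
\[
\Gamma_{n,d}(E\cap Q)\ge c(n)r^d.
\]
\end{theorem}

\begin{coro}\label{c:dim}
If $E\subset\R^n$ is compact and $\Gamma_{n,d}(E)=0$, then the topological dimension of $E$ is at most $d-1$.
\end{coro}

\begin{remark}
With $\cH^d$ in place of $\Gamma_{n,d}$, Corollary \ref{c:dim} is the theorem of Szpilrajn \cite[Chapter VII]{HW}. With Hausdorff content in place of $\Gamma_{n,d}$, Theorem \ref{t:link} follows from the Federer--Fleming projection \cite{FF}. Capacity may vanish on sets of positive content, so our statements are stronger.

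If the event that $\partial D$ is linked with $E$ were replaced by the event that $D$ meets $E$, then \eqref{e:main} would become the quantitative form of Vitushkin's conjecture discussed in \cite{DV}. We make no claim about that conjecture.
\end{remark}

\subsection{Outline of the paper and proof ideas}

Section \ref{s:prelim} collects the known results we need and constructs the capacitary potential. A superlevel set $\Omega$ of this potential contains $E$, has comparable capacity, and its Whitney cubes cut $E$ into pieces whose capacities have a controlled sum. This decomposition, and the induction on scales in which we use it, are adapted from Tolsa's proof of the semiadditivity of $\gamma$ \cite{To03}; see also \cite{Vo,Pr}.

In Section \ref{s:approx} we approximate a closed set by a random polyhedron. The construction is a probabilistic version of the Federer--Fleming projection. The polyhedron inherits linking, and its expected area in a cube $Q$ is controlled by $p_E(7Q)\ell(Q)^d$.

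In Section \ref{s:finite} we show that a linked polyhedron of bounded area has capacity $\gtrsim1$. Following an idea of David and Semmes \cite{DS00} (see also \cite{Da04}), we minimize an area functional in which leaving the polyhedron is expensive. We then prove that the minimizer locally has PBP, and apply a theorem from \cite{DV}.

Theorem \ref{t:main} is proved in Section \ref{s:general}. We take a cube in which the ratio of the two sides of \eqref{e:main} is nearly maximal. Then \eqref{e:main} holds, with about the same ratio, in the Whitney cubes of $\Omega$, and this is exactly what is needed to bound the area of the polyhedron. Since the polyhedron lies in $\Omega$, the capacity of $E$ cannot be small. Sections \ref{s:boundary} and \ref{s:graphs} contain the proofs of the remaining results.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

We write $\Gamma=\Gamma_{n,d}$. This set function is monotone, translation invariant and homogeneous of degree $d$. The implicit constants in $\lesssim$ and $\sim$ depend only on $n$, unless we say otherwise.

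The Euclidean norm is $|x|$, and $B(x,r)$ is a Euclidean ball. The maximum norm is $\|x\|$, and $Q(x,r)=\{y:\|y-x\|\le r\}$. \emph{Distances, and Lipschitz constants of scale functions, refer to the maximum norm.} Cubes have sides parallel to the axes and are closed, except that dyadic cubes have the form $\prod[a_i,a_i+\ell)$. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $\lambda Q=Q(x_Q,\lambda\ell(Q)/2)$. We put
\[
Q_0=[-1,1]^n,\qquad \ve_0=10^{-3}.
\]

\subsection{Capacity and potentials}

We rely on the following theorem. It is due to Tolsa for $n=2$, to Volberg for $d=n-1$, and to Prat in general.

\begin{theorem}[\cite{To03,Vo,Pr}]\label{t:prat}
For compact $F\subset\R^n$, the capacity $\Gamma(F)$ is comparable to the supremum of $\mu(F)$ over either of the following classes of positive measures on $F$:
\begin{enumerate}
\item those with $\|\kk*\mu\|_\infty\le1$;
\item those with $\mu(B(x,r))\le r^d$ for all $x,r$, for which the truncated singular integrals with kernel $\kk$ have norm at most $1$ on $L^2(\mu)$.
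\end{enumerate}
\end{theorem}

Class (1) is closed under weak limits. Hence, for a decreasing sequence of compact sets,
\begin{equation}\label{e:outer}
\lim_j\Gamma(F_j)\lesssim\Gamma\Big(\bigcap_jF_j\Big).
\end{equation}
If $H=\cH^{d+1}_\infty(F)$, Frostman's lemma gives a measure $\mu$ on $F$ with mass $\sim H$ and $\mu(B(x,r))\le r^{d+1}$. Then $|\kk*\mu|\lesssim H^{1/(d+1)}$, and so
\begin{equation}\label{e:content}
\cH^{d+1}_\infty(F)\lesssim\Gamma(F)^{1+1/d}.
\end{equation}
In particular, $\Gamma(Q)\gtrsim\ell(Q)^d$ for every cube.

For a vector field $g\in L^1\cap L^\infty(\R^n;\R^n)$ we define $Rg(x)=\int\kk(x-y)\cdot g(y)\,dy$ and
\[
Ug(x)=\sup_{r>0}\bigg(\Big|\int_{|x-y|>r}\kk(x-y)\cdot g(y)\,dy\Big|+\frac1{r^d}\int_{B(x,r)}|g|\bigg).
\]
The function $Ug$ is lower semicontinuous, and $Ug\ge|Rg|$. If $\mu$ is in class (2), then the maximal singular integral maps finite measures boundedly to $L^{1,\infty}(\mu)$, see \cite{NTV} or \cite[Chapter 2]{To14}. So does the second term in $Ug$, by the growth of $\mu$ and the $5r$-covering lemma. Therefore
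\begin{equation}\label{e:weak}
\Gamma(X)\lesssim\|g\|_1/\lambda\quad\text{for every compact }X\subset\{Ug>\lambda\}.
\end{equation}

\begin{lemma}\label{l:potential}
There is $\lambda_0=\lambda_0(n)\in(0,1/2)$ with the following property. If $F$ is compact and nonempty and $t>\Gamma(F)$, then there is $g\in L^1\cap L^\infty$ such that $\|g\|_1\lesssim t$, $Ug\ge1$ on $F$, and
\begin{equation}\label{e:local}
\Gamma(F\cap35Q)\lesssim\int_{100Q}|g|
\end{equation}
for every cube $Q$ such that $10^4Q$ contains a point where $Ug\le\lambda_0$.
\end{lemma}

\begin{proof}
By \eqref{e:outer}, some closed $\ve$-neighborhood of $F$ has capacity at most $t'=Ct$. Let $\varphi\ge0$ be a smooth even function with integral $1$, supported in $B(0,\ve)$. The fields $\kk*\varphi*\mu$, where $\mu$ is a probability measure on $F$, form a convex subset of $C_0(\R^n;\R^n)$. All of them have norm at least $1/t'$. By the Hahn--Banach theorem there is a vector measure $\xi$ of norm $1$ with
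\[
\int(\kk*\varphi)(y-x)\cdot d\xi(y)\ge1/t'\quad\text{for all }x\in F.
\]
Put $g=-t'\varphi*\xi$. Then $\|g\|_1\le t'$ and $Rg\ge1$ on $F$.

Suppose that $x_0\in10^4Q$ and $Ug(x_0)\le\lambda_0$. Let $B=B(x_0,10^5\sqrt n\,\ell(Q))$ and $x\in F\cap35Q$. For $y\notin B$ we have $|\kk(x-y)-\kk(x_0-y)|\lesssim\ell(Q)|y-x_0|^{-d-1}$. Summing over dyadic annuli gives
\[
|R(g1_{\R^n\setminus B})(x)|\lesssim Ug(x_0).
\]
Also $|R(g1_{B\setminus100Q})(x)|\lesssim\ell(Q)^{-d}\int_B|g|\lesssim Ug(x_0)$. If $\lambda_0$ is small, it follows that $R(g1_{100Q})>1/2$ on $F\cap35Q$. Now apply \eqref{e:weak} to $g1_{100Q}$.
\end{proof}

\subsection{Plenty of big projections}

Let $\cG(n,d)$ be the Grassmannian with the metric $\|\pi_V-\pi_W\|_{\rm op}$, where $\pi_V$ is the orthogonal projection onto $V$. A set $\Sigma$ has PBP with constant $c>0$ if for all $x\in\Sigma$ and $0<r<\diam\Sigma$ there is $V_0\in\cG(n,d)$ such that
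\[
\cH^d(\pi_V(\Sigma\cap B(x,r)))\ge cr^d\quad\text{for all }V\in B(V_0,c).
\]

\begin{theorem}[{\cite[Theorem 1.7]{DV}}]\label{t:DV}
Let $\Sigma\subset\R^n$ be compact, with PBP and $0<\cH^d(\Sigma)<\infty$. Then every compact $X\subset\Sigma$ satisfies
\[
\Gamma(X)\gtrsim\cH^d_\infty(X)^{3/2}\,\cH^d(\Sigma)^{-1/2},
\]
with a constant depending only on $n$ and the PBP constant.
\end{theorem}

\subsection{Random simplices}

We work with normalized singular chains, that is, modulo degenerate simplices. This does not change homology. The affine simplex $[y_0,\dots,y_k]$ is then zero whenever two consecutive vertices coincide. Among tuples of distinct points, the condition that $\partial[y_0,\dots,y_m]$ is linked with a closed set is closed. So all events below are Borel.

\begin{lemma}\label{l:random}
Let $k\le m$, and let $y_0,\dots,y_k$ be independent and uniformly distributed in a cube of side $\ell$. For all $x\in\R^n$ and $s>0$,
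\[
\Prob\big([y_0,\dots,y_k]\text{ meets }Q(x,s)\big)\lesssim(s/\ell)^{n-k}.
\]
\end{lemma}

\begin{proof}
We may assume that $s\le\ell$. Fix an $(s/\ell)$-net of barycentric coordinates $(t_i)$ with $\lesssim(\ell/s)^k$ elements. If the simplex meets $Q(x,s)$, then $\sum t_iy_i\in Q(x,Cs)$ for some element of the net. Each $\sum t_iy_i$ has density $\lesssim\ell^{-n}$, because some $t_i$ is at least $1/(k+1)$.
\end{proof}

\section{Approximation by polyhedra}\label{s:approx}

\subsection{Barriers}

Let $\delta\le1/100$ be a power of $2$. We use the Freudenthal triangulation of $\R^n$ with mesh $\delta$. Its simplices are the sequences $(v_0,\dots,v_k)$ of distinct points of $\delta\Z^n$ such that $v_0\le\dots\le v_k$ in every coordinate and $v_k-v_0\in\delta\{0,1\}^n$. The word \emph{simplicial} refers to this triangulation. If $Z$ is compact, the closed simplices meeting $Z$ form a subcomplex within distance $\delta$ of $Z$. Any cycle supported on $Z$ is homologous in this subcomplex to a simplicial cycle.

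Let $\sigma$ be an $m$-simplex of the triangulation, with barycenter $b_\sigma$. Its \emph{dual block} $\sigma^*$ is the union of the closed simplices of the barycentric subdivision all of whose vertices are barycenters of simplices containing $\sigma$. It is a union of $d$-simplices, it lies in $Q(b_\sigma,\delta)$, and $\cH^d(\sigma^*)\sim\delta^d$. It meets no $m$-simplex of the triangulation other than $\sigma$, and distinct blocks overlap in $\cH^d$-null sets. For a family $\cS$ of $m$-simplices put
\[
T(\cS)=\bigcup_{\sigma\in\cS}\sigma^*,\qquad \nu_\cS(X)=\delta^d\,\#\{\sigma\in\cS:b_\sigma\in X\}.
\]
If $\partial D$ is linked with a set, then $D$ meets that set. So Lemma \ref{l:random} gives, for every cube $Q$ with $\ell(Q)\ge\delta$,
\begin{equation}\label{e:psize}
p_{T(\cS)}(Q)\lesssim\ell(Q)^{-d}\,\nu_\cS\big(\{x:\dist(x,Q)\le\delta\}\big).
\end{equation}

\begin{definition}
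A family $\cS$ of $m$-simplices is a \emph{barrier} for a simplicial $(m-1)$-cycle $z$ if every simplicial chain with boundary $z$ uses a simplex from $\cS$.
\end{definition}

\begin{lemma}\label{l:barrier}
If $\cS$ is a barrier for $z$, then $z$ is linked with $T(\cS)$.
\end{lemma}

\begin{proof}
Let $X$ be the subcomplex of simplices which have no face in $\cS$. It contains $z$. The set $T(\cS)$ is the union of the closed simplices of the barycentric subdivision which are disjoint from $X$. Hence $\R^n\setminus T(\cS)$ retracts onto $X$, see \cite[\S70]{Mu}. If $z$ bounded in $\R^n\setminus T(\cS)$, it would bound a simplicial chain in $X$.
\end{proof}

\subsection{A random deformation}\label{s:deform}

Fix a closed set $T$ and an $\ve_0$-Lipschitz \emph{scale function} $h:\R^n\to[0,\infty)$. Put $h_\delta=\max(h,\delta)$, and let $\cP$ be the family of maximal dyadic cubes with $\ell(Q)\le\inf_Qh_\delta$. These cubes partition $\R^n$ and have side at least $\delta$. By maximality and the Lipschitz condition,
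\begin{equation}\label{e:whitney}
0.9\,\ell(Q)\le h_\delta\le2.1\,\ell(Q)\quad\text{on }100Q,\qquad Q\in\cP.
\end{equation}
Consequently, if $100Q$ meets $100Q'$, then $\ell(Q')\le2\ell(Q)$. In particular, the cubes $100Q$ have bounded overlap.

Call $Q\in\cP$ \emph{small} if $\ell(Q)=\delta$, and \emph{large} otherwise. Points where $h<2\delta$ lie in small cubes, and points where $h\ge3\delta$ lie in large cubes. For small $Q$, let $y_Q$ be the only point of $Q\cap\delta\Z^n$. For large $Q$, choose $y_Q\in Q$ uniformly at random, independently for different cubes. Define $\Phi(v)=y_Q$ for $v\in Q\cap\delta\Z^n$. Then
\[
\Phi(v_0,\dots,v_k)=[\Phi(v_0),\dots,\Phi(v_k)]
\]
defines a chain map from simplicial to singular chains.

A simplex is \emph{fixed} if all its vertices lie in small cubes, and \emph{moving} otherwise. Let $\cS_\Phi$ be the family of $m$-simplices $\sigma$ such that $\partial\Phi\sigma$ is linked with $T$. For $Q\in\cP$, let $\cS_\Phi(Q)$ consist of the moving simplices in $\cS_\Phi$ whose first vertex lies in $Q$. Let $A_Q$ be the event that $\cS_\Phi(Q)\ne\varnothing$.

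\begin{lemma}\label{l:deform}
The following hold.
\begin{enumerate}
\item[(a)] If a simplicial cycle $z$ is linked with $T$ and its vertices lie in small cubes, then $\cS_\Phi$ is a barrier for $z$.
\item[(b)] Every fixed simplex in $\cS_\Phi$ meets $T$. If $T=T(\cS)$, it belongs to $\cS$.
\item[(c)] A simplex with first vertex in $Q\in\cP$ lies in $3Q$. The event $A_Q$ depends only on the points $y_{Q'}$ with $Q'\subset7Q$, and it can occur only if $7Q$ meets $T$.
\item[(d)] $\delta^d\,\#\cS_\Phi(Q)\lesssim\ell(Q)^d$.
\item[(e)] If $\ell(Q)\ge4\delta$, then $\Prob(A_Q)\lesssim p_T(7Q)$.
\item[(f)] If $T=T(\cS)$, then $\Prob(A_Q)\lesssim\nu_\cS(9Q)/\ell(Q)^d$ for all $Q\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $z=\partial\sum a_\sigma\sigma$, where no $\sigma$ belongs to $\cS_\Phi$. Then $z=\Phi z=\sum a_\sigma\partial\Phi\sigma$, and each term bounds in $\R^n\setminus T$. This proves (a).

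If $\sigma\in\cS_\Phi$, then $\Phi\sigma$ meets $T$. This gives (b). Let $\sigma=(v_0,\dots,v_m)$ with $v_0\in Q$, and let $Q_j'\in\cP$ contain $v_j$. Then $v_j\in3Q$, so $\ell(Q)/2\le\ell(Q'_j)\le2\ell(Q)$ and $Q'_j\subset7Q$. This gives (c).

Now suppose that $\sigma\in\cS_\Phi(Q)$. Since $\Phi\sigma\ne0$, we have $Q'_j\ne Q'_{j+1}$ for each $j$. So $v_j$ and $v_{j+1}$ lie in different dyadic cubes of side $s=\max(\ell(Q)/2,\delta)$. This means that some coordinate increases from $s\Z-\delta$ to $s\Z$ at the $j$-th step. Each coordinate increases at most once along $\sigma$, so $m$ different coordinates of $v_0$ belong to $s\Z-\delta$. There are $\lesssim(\ell(Q)/\delta)^{n-m}$ such points $v_0\in Q$, and (d) follows.

If $v_i$ and $v_k$ lie in the same cube, then so do all the vertices between them. Hence $Q'_0,\dots,Q'_m$ are distinct. If $\ell(Q)\ge4\delta$, they are all large. The corresponding random points then have a joint density bounded by a constant times the uniform density on $(7Q)^{m+1}$. There are boundedly many possible tuples of cubes, which proves (e).

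For $\ell(Q)\ge4\delta$, (f) follows from (e) and \eqref{e:psize}. If $\ell(Q)\le2\delta$ and $7Q$ meets $T(\cS)$, then $\nu_\cS(9Q)\ge\delta^d\gtrsim\ell(Q)^d$, so (f) is trivial.
\end{proof}

\section{The finite measure case}\label{s:finite}

Let $\cS_\infty$ be the family of $m$-simplices which are not contained in $4Q_0$. In this section $Z\subset Q_0$ is compact and nonempty, and $z$ is a simplicial $(m-1)$-cycle supported within distance $\delta$ of $Z$. We write
\[
\rho(x)=\delta+\dist(x,Z),\qquad\rho_\sigma=\rho(b_\sigma).
\]

\begin{propo}\label{p:finite}
For every $A\ge1$ there are $c(A),\delta(A)>0$, depending only on $A$ and $n$, such that the following holds for $\delta\le\delta(A)$. Let $\cS_0$ be a family of $m$-simplices contained in $4Q_0$. Suppose that $\cS_0\cup\cS_\infty$ is a barrier for $z$, and that
\begin{equation}\label{e:A}
\sum_{\sigma\in\cS_0}\delta^d\rho_\sigma^{-d-1/2}\le A.
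\end{equation}
Then $\Gamma(T(\cS_0))\ge c(A)$.
\end{propo}

The proof occupies the rest of the section.

\subsection{A minimal barrier}

We first show that barriers cannot be too small.

\begin{lemma}\label{l:lower}
There is $c_0=c_0(n)\in(0,1)$ such that every barrier $\cS$ for $z$ satisfies
\[
\sum_{\sigma\in\cS:\ b_\sigma\in3Q_0}\delta^d\rho_\sigma^{-d}\ge c_0.
\]
\end{lemma}

\begin{proof}
Apply the construction of Section \ref{s:deform} with $T=T(\cS)$ and $h=\ve_0\dist(\cdot,Z)$. If $Q\in\cP$ meets $2Q_0$, then $9Q\subset3Q_0$, and $\rho\sim\ell(Q)$ on $9Q$ by \eqref{e:whitney}. By Lemmas \ref{l:barrier} and \ref{l:deform}(a), $\cS_\Phi$ is a barrier for $z$. Since $z$ bounds a simplicial chain in $2Q_0$, the family $\cS_\Phi$ always contains a simplex $\sigma\subset2Q_0$.

If $\sigma$ is fixed for some $\Phi$, then $\sigma\in\cS$ and $\rho_\sigma\sim\delta$, and we are done. Otherwise, Lemma \ref{l:deform}(f) and bounded overlap give
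\[
1\le\sum_{Q\cap2Q_0\ne\varnothing}\Prob(A_Q)\lesssim\sum_{Q\cap2Q_0\ne\varnothing}\frac{\nu_\cS(9Q)}{\ell(Q)^d}\lesssim\sum_{\sigma\in\cS:\ b_\sigma\in3Q_0}\delta^d\rho_\sigma^{-d}.\qedhere
\]
\end{proof}

Put $M=12A/c_0$ and $\eta=(c_0/4A)^2\le1/16$. Let $w_\sigma=1$ for $\sigma\in\cS_0$, and $w_\sigma=M$ otherwise. Among the finitely many barriers for $z$ which contain $\cS_\infty$, let $\cS$ minimize
\[
J(\cS)=\sum_{\sigma\in\cS\setminus\cS_\infty}w_\sigma\delta^d\rho_\sigma^{-d}.
\]
From now on $T=T(\cS)$, $\nu=\nu_\cS$ and $\theta(x,r)=r^{-d}\nu(Q(x,r))$. In the rest of this section, implicit constants may depend on $A$, and $\delta$ is small depending on $A$.

Since $\rho\le6$ on $4Q_0$, we have $J(\cS)\le J(\cS_0\cup\cS_\infty)\le3A$. Consider the sum in Lemma \ref{l:lower}. The simplices outside $\cS_0$ contribute at most $3A/M=c_0/4$. By \eqref{e:A}, those in $\cS_0$ with $\rho_\sigma<\eta$ contribute at most $A\eta^{1/2}=c_0/4$. Therefore
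\[
\delta^d\,\#\{\sigma\in\cS\cap\cS_0:\ b_\sigma\in3Q_0,\ \rho_\sigma\ge\eta\}\ge c_0\eta^d/2.
\]
Put $r_0=\eta/100$. By the pigeonhole principle there is $x_0\in3Q_0$ with $\rho(x_0)\ge\eta$ such that
\begin{equation}\label{e:S1}
\cS_1=\{\sigma\in\cS\cap\cS_0:b_\sigma\in Q(x_0,r_0)\}\quad\text{satisfies}\quad\delta^d\,\#\cS_1\gtrsim1.
\end{equation}
The cube $Q(x_0,50r_0)$ meets neither $z$ nor any simplex from $\cS_\infty$, and $\rho\sim1$ on it. In particular,
\begin{equation}\label{e:total}
\nu(Q(x_0,50r_0))\lesssim1.
\end{equation}

\subsection{Ahlfors regularity}

All the information we need from minimality is contained in the next lemma.

\begin{lemma}\label{l:compare}
There is $C_1=C_1(A,n)$ with the following property. If $0<\tau\le10^{-4}$, $x\in Q(x_0,20r_0)$ and $8\delta/\tau\le r\le r_0$, then
\begin{equation}\label{e:compare}
\theta(x,r)\le C_1\tau\,\theta(x,3r)+C_1\tau^{-m}.
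\end{equation}
The last term may be omitted unless there is a cube $Q'\subset Q(x,2r)$ with
\begin{equation}\label{e:essential}
\tau r\le\ell(Q')\le7\tau r\quad\text{and}\quad p_T(Q')\ge\tau^n/C_1.
\end{equation}
\end{lemma}

\begin{proof}
By averaging, there is $s\in[3r/2,2r]$ such that the shell
\[
H=\big\{y:\big|\,\|y-x\|-s\,\big|\le2\tau r/\ve_0\big\}
\]
satisfies $\nu(H)\lesssim\tau\,\nu(Q(x,3r))$. Apply the construction of Section \ref{s:deform} to $T$, with
\[
h(y)=\min\big(\tau r,\ \ve_0(s-\|y-x\|)_+\big).
\]
All moving simplices lie in $Q(x,3r)$, and the vertices of $z$ lie in small cubes. Since $h=\tau r\ge8\delta$ on $Q(x,r+\delta)$, every simplex with barycenter in $Q(x,r)$ is moving.

Let $\cS'$ consist of the fixed simplices of $\cS$ and the moving simplices of $\cS_\Phi$. It contains $\cS_\infty$, and it contains $\cS_\Phi$ by Lemma \ref{l:deform}(b). So it is a barrier for $z$, and $J(\cS)\le J(\cS')$. We cancel the fixed simplices and use Lemma \ref{l:deform}(d). For every $\Phi$ we get
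\begin{equation}\label{e:sum}
\nu(Q(x,r))\lesssim\sum_{Q\in\cP}\ell(Q)^d\,1_{A_Q}.
\end{equation}
Only cubes such that $h>0$ somewhere on $3Q$ contribute. Call such a cube \emph{inner} if $h=\tau r$ on $100Q$, and \emph{outer} otherwise.

If $Q$ is outer, then $\ell(Q)\le\tau r$, and $100Q$ contains a point with $\|y-x\|<s$ and a point with $\|y-x\|>s-\tau r/\ve_0$. Hence $9Q\subset H$. By Lemma \ref{l:deform}(f), the outer cubes contribute $\lesssim\nu(H)$ to the expectation of the sum in \eqref{e:sum}. So they contribute $\lesssim\nu(H)$ to the sum with probability at least $2/3$.

If $Q$ is inner, then $\tau r/2.1\le\ell(Q)\le\tau r$, so $\ell(Q)\ge4\delta$. Also $7Q\subset Q(x,2r)$. There are $\lesssim\tau^{-n}$ inner cubes, and they always contribute $\lesssim\tau^{-m}r^d$. This proves \eqref{e:compare}.

Suppose that no cube satisfies \eqref{e:essential}, and that $C_1$ is large. By Lemma \ref{l:deform}(e), with probability at least $2/3$ no event $A_Q$ with $Q$ inner occurs. So for some $\Phi$ the inner cubes contribute nothing and the outer cubes contribute $\lesssim\nu(H)$.
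\end{proof}

\begin{lemma}\label{l:ADR}
Let $x\in Q(x_0,20r_0)$ and $\delta\le r\le r_0$. Then $\theta(x,r)\lesssim1$. If $x\in T$, then also $\theta(x,r)\gtrsim1$.
\end{lemma}

\begin{proof}
Fix $\tau=\min(10^{-4},1/(2C_1))$, and put $r_*=8\delta/\tau$. For $r\le3r_*$ both bounds are trivial, since $r\sim\delta$ and each point of $T$ is within distance $\delta$ of a barycenter $b_\sigma$ with $\sigma\in\cS$.

For $r_*\le r\le r_0$, \eqref{e:compare} gives $\theta(x,r)\le\frac12\theta(x,3r)+C$. We iterate until the radius exceeds $r_0$, and use \eqref{e:total}. This gives the upper bound.

Let $x\in T$, and suppose that $\theta(x,3r)\le\ve$ for some $r\in[r_*,r_0/3]$. By \eqref{e:psize}, every cube $Q'\subset Q(x,2r)$ with $\ell(Q')\ge\tau r$ has $p_T(Q')\lesssim\ve$. If $\ve$ is small, this rules out \eqref{e:essential}, and so $\theta(x,r)\le\frac12\theta(x,3r)\le\ve$. Repeating the argument, we reach a radius in $[r_*,3r_*)$ at which $\theta\le\ve$. For small $\ve$ this contradicts the trivial bound.
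\end{proof}

\subsection{The PBP property}

\begin{lemma}\label{l:PBP}
There is $c=c(A,n)>0$ such that for all $x\in T\cap Q(x_0,10r_0)$ and $0<r\le r_0/3$ there is $V_0\in\cG(n,d)$ with
\[
\cH^d\big(\pi_V(T\cap Q(x,3r))\big)\ge cr^d\quad\text{for all }V\in B(V_0,c).
\]
\end{lemma}

\begin{proof}
The point $x$ lies in a $d$-simplex contained in $T$. Up to translation and dilation by $\delta$, there are finitely many such simplices. If $r\lesssim\delta$, we may therefore take $V_0$ parallel to this simplex. So assume that $r\ge C\delta$, with $C$ large.

By Lemma \ref{l:ADR}, we can fix $\tau\sim1$ so small that $C_1\tau\,\theta(x,3r)<\theta(x,r)$. Lemma \ref{l:compare} then gives a cube $Q'\subset Q(x,2r)$ of side $\ell\sim r$ with $p_T(Q')\gtrsim1$.

Let $a\in(0,1)$ be a small constant; we may assume that $a\ell\ge3\delta$. By Lemma \ref{l:ADR}, the set $T\cap3Q'$ can be covered by $\lesssim a^{-d}$ cubes of side $2a\ell$. Let $D$ be a random $m$-simplex in $Q'$. Lemma \ref{l:random}, applied to the faces of $D$, gives
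\[
\Prob\big(\dist(\partial D,T)\le a\ell\big)\lesssim a^{-d}a^{d+1}=a.
\]
Fix $a$ so that this probability is less than $p_T(Q')$. Then there is a simplex $D\subset Q'$ such that $\partial D$ is linked with $T$ and $\dist(\partial D,T)>a\ell$.

Let $V_0$ be the orthogonal complement of an $m$-plane containing $D$, and let $y_0\in D$. Take $V\in B(V_0,c')$ and $b\in V$ with $|b-\pi_Vy_0|\le c'\ell$. The orthogonal projection onto the $m$-plane $L=\pi_V^{-1}(b)$ moves each $y\in D$ by
\[
|\pi_Vy-b|\le|(\pi_V-\pi_{V_0})(y-y_0)|+c'\ell\le c'(\sqrt n+1)\ell.
\]
For small $c'$ this is less than $a\ell$. So $\partial D$ is homotopic in $\R^n\setminus T$ to the boundary of the projection of $D$. That projection must therefore meet $T$, and it lies in $L\cap Q(x,3r)$. Thus $\pi_V(T\cap Q(x,3r))$ contains a $d$-dimensional ball of radius $c'\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
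Let $X_0=T(\cS_1)\subset T(\cS_0)\cap Q(x_0,2r_0)$, and define
\[
X_{j+1}=\{y\in T:\dist(y,X_j)\le2^{-j}r_0\},\qquad\Sigma=\overline{\bigcup_{j\ge0}X_j}.
\]
Then $\Sigma\subset T\cap Q(x_0,4r_0)$, so $\cH^d(\Sigma)\lesssim1$ by \eqref{e:total}. For every $x\in\Sigma$ and $j\ge0$ there is $y\in X_j$ with $\|x-y\|\le2^{1-j}r_0$, and then
\[
T\cap Q(y,2^{-j}r_0)\subset\Sigma\cap Q(x,3\cdot2^{-j}r_0).
\]
By Lemma \ref{l:PBP}, $\Sigma$ has PBP with a constant depending only on $A$ and $n$.

By \eqref{e:S1}, $\cH^d(X_0)\gtrsim1$. Moreover, $\cH^d(X_0\cap Q(x,r))\lesssim r^d$ for all $x\in X_0$ and $r>0$. This follows from Lemma \ref{l:ADR} and \eqref{e:total} if $r\ge\delta$, and it is clear if $r<\delta$. Hence $\cH^d_\infty(X_0)\gtrsim1$. Theorem \ref{t:DV} now gives $\Gamma(T(\cS_0))\ge\Gamma(X_0)\gtrsim1$.
\end{proof}

\section{The general case}\label{s:general}

In this section we prove Theorem \ref{t:main}. Implicit constants again depend only on $n$.

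\subsection{An almost extremal cube}

Replacing $E$ by its closed $\ve$-neighborhood can only increase $p_E(Q)$. By \eqref{e:outer}, it is enough to prove \eqref{e:main} for these neighborhoods, with a constant independent of $\ve$. So assume that $E$ is a nonempty union of cubes of side $2\ve$. Fix $L>0$, and put
\[
A_*=\sup\bigg\{\frac{p_E(Q)\ell(Q)^d}{\Gamma(E\cap5Q)}:\ Q\cap E\ne\varnothing,\ \ell(Q)\le L\bigg\}.
\]
Cubes which miss $E$ have $p_E(Q)=0$. If $Q$ meets $E$, then $E\cap5Q$ contains a cube of side $\min(\ve,\ell(Q))$. Hence $A_*<\infty$. We have to show that $A_*\lesssim1$, and we may assume that $A_*$ exceeds a large dimensional constant.

Choose a cube for which the ratio is greater than $A_*/2$. After a translation and a dilation, this cube is $Q_0$, and $L\ge2$. Put
\[
p=p_E(Q_0)\in(0,1],\qquad F=E\cap5Q_0,\qquad t=2^{d+1}p/A_*.
\]
Then $\Gamma(F)<t<1$. Let $g$ be given by Lemma \ref{l:potential}, and let
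\[
\Omega=\{Ug>\lambda_0\},\qquad h=\ve_0\dist(\cdot,\R^n\setminus\Omega).
\]
The set $\Omega$ is open and contains $F$. By \eqref{e:weak},
\begin{equation}\label{e:Omega}
\Gamma(X)\lesssim t\quad\text{for every compact }X\subset\Omega.
\end{equation}
In particular, the cubes contained in $\Omega$ have side $\lesssim t^{1/d}$, so we may assume that $h\le10^{-3}$.

Consider the maximal dyadic cubes with $\ell(Q)\le\inf_Qh$. Let $\cW$ consist of those for which $Q$ meets $4Q_0$ and $7Q$ meets $F$. They satisfy \eqref{e:whitney} with $h$ in place of $h_\delta$. So $\cW$ is finite, the cubes $100Q$ lie in $\Omega$ and have bounded overlap, and $10^4Q\not\subset\Omega$. Also $35Q\subset5Q_0$ and $\ell(7Q)\le L$. The definition of $A_*$ and \eqref{e:local} give
\begin{equation}\label{e:key}
\sum_{Q\in\cW}p_E(7Q)\,\ell(Q)^d\lesssim A_*\sum_{Q\in\cW}\Gamma(F\cap35Q)\lesssim A_*\|g\|_1\lesssim p.
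\end{equation}
The point of this estimate is that $A_*$ has disappeared from the right hand side.

\subsection{Choice of the cycle}

Let $D$ be a random $m$-simplex in $Q_0$. By Lemma \ref{l:random},
\begin{equation}\label{e:faces}
\Prob(\dist(x,\partial D)\le s)\lesssim s^{d+1}\quad\text{for all }x\in\R^n,\ s>0.
\end{equation}
So $\partial D$ meets a compact set $X$ with probability $\lesssim\cH^{d+1}_\infty(X)$. We exhaust $\Omega$ by compact sets and use \eqref{e:content} and \eqref{e:Omega} to get
\[
\Prob(\partial D\text{ meets }\Omega)\lesssim t^{1+1/d}\lesssim p/A_*.
\]
Since $A_*$ is large, this probability is at most $p/3$.

It also follows from \eqref{e:faces} that $\dist(x,\partial D)^{-d-1/2}$ has expectation $\lesssim1$ for every $x$. By \eqref{e:key} and Markov's inequality, there is $C_2=C_2(n)$ such that
\begin{equation}\label{e:weighted}
\sum_{Q\in\cW}p_E(7Q)\,\ell(Q)^d\dist(x_Q,\partial D)^{-d-1/2}\le C_2
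\end{equation}
outside an event of probability $p/3$.

Finally, $\partial D$ is linked with $E$ with probability $p$. So we may fix $D$ such that $\partial D$ is linked with $E$, its support $Z$ is disjoint from $\Omega$, and \eqref{e:weighted} holds. Since $E\cap Q_0\subset\Omega$, we have $\dist(Z,E)>0$.

\subsection{The approximating polyhedron}

Take $\delta$ so small that $\delta<\dist(Z,E)$ and $10\delta\le\min_Fh$. Let $z$ be a simplicial cycle within distance $\delta$ of $Z$ which is homologous to $\partial D$ in $\R^n\setminus E$. Apply the construction of Section \ref{s:deform} with $T=E$ and the scale function $h$. Since $h=0$ on $Z$, the vertices of $z$ lie in small cubes. Hence $\cS_\Phi$ is a barrier for $z$. Let $\cS_0$ consist of the simplices of $\cS_\Phi$ which are contained in $4Q_0$. Then $\cS_0\cup\cS_\infty$ is a barrier for $z$.

Let $\sigma\in\cS_0$, and let $Q\in\cP$ contain its first vertex. Then $7Q\subset5Q_0$, and $7Q$ meets $E$ by Lemma \ref{l:deform}(b) and (c). So $7Q$ meets $F$. By \eqref{e:whitney} and the choice of $\delta$, we have $\ell(Q)\ge4\delta$ and $h_\delta=h$ on $100Q$. It follows that $Q\in\cW$ and $\sigma\in\cS_\Phi(Q)$. Since $100Q\subset\Omega$ and $Z\cap\Omega=\varnothing$, we also have
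\[
\sigma^*\subset5Q\subset\Omega\quad\text{and}\quad\rho_\sigma\gtrsim\dist(x_Q,Z).
\]
By Lemma \ref{l:deform}(d), (e) and \eqref{e:weighted}, the expectation of $\sum_{\sigma\in\cS_0}\delta^d\rho_\sigma^{-d-1/2}$ is at most a constant $A=A(n)\ge1$. This constant does not depend on $\delta$, so we may assume that $\delta\le\delta(A)$.

Choose $\Phi$ for which \eqref{e:A} holds. The compact set $T(\cS_0)$ lies in $\Omega$. By Proposition \ref{p:finite} and \eqref{e:Omega},
\[
c(A)\le\Gamma(T(\cS_0))\lesssim t\lesssim1/A_*.
\]
Thus $A_*\lesssim1$, and Theorem \ref{t:main} is proved. \qed

\section{The outer boundary}\label{s:boundary}

In this section $d=n-1$ and $m=1$.

\subsection{Comparability}

\begin{proof}[Proof of Theorem \ref{t:boundary}]
The first inequality holds because $\partial_oK\subset K$. Let $W$ be the unbounded component of $\R^n\setminus K$, and let $F=\partial W$. Given $t>\Gamma(F)$, let $g$ be as in Lemma \ref{l:potential}. We claim that $Ug>\lambda$ on $K$, for some small $\lambda=\lambda(n)\in(0,\lambda_0]$. Then \eqref{e:weak} gives $\Gamma(K)\lesssim t$, which proves the theorem.

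On $F$ we have $Ug\ge1$. Let $x\in K\setminus F$, and suppose that $Ug(x)\le\lambda$. Since $x\notin\overline W$, the density of $W$ in $Q(x,r)$ vanishes for small $r$. It is continuous in $r$ and tends to $1$ as $r\to\infty$. So there is a cube $Q$ centered at $x$ with $|Q\cap W|=|Q|/2$. Every path from $W$ to its complement meets $F$, and therefore $p_F(Q)\ge1/2$. By Theorem \ref{t:main} and \eqref{e:local},
\[
\ell(Q)^d\lesssim\Gamma(F\cap5Q)\lesssim\int_{100Q}|g|\lesssim Ug(x)\,\ell(Q)^d\le\lambda\,\ell(Q)^d.
\]
This is impossible if $\lambda$ is small.
\end{proof}

\subsection{Failure of equality}

Our example is a ball covered with short studs.

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $\ve>0$ be small, and let $N_\ve$ be a maximal subset of $\mathbb S^{n-1}$ whose points are at Euclidean distance at least $10\ve$ from each other. Put
\[
K_\ve=\overline B(0,1-\ve)\cup\big\{s\omega:\ 0\le s\le1,\ \omega\in\mathbb S^{n-1},\ |\omega-a|\le\ve\text{ for some }a\in N_\ve\big\}.
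\]
This set is star-shaped, so $\partial_oK_\ve=\partial K_\ve$. Let $\alpha=\cH^{n-1}(\mathbb S^{n-1})$. Testing with a multiple of the fundamental solution, made constant on $B(0,1-\ve)$, gives $\kappa(K_\ve)\ge\alpha(1-\ve)^{n-1}$. It is therefore enough to show that $\limsup_{\ve\to0}\kappa(\partial K_\ve)<\alpha$.

Suppose not. Along a sequence $\ve\to0$ there are $1$-Lipschitz functions $f_\ve$, harmonic off $\partial K_\ve$, with $\langle\Delta f_\ve,1\rangle\ge\alpha-o(1)$. This quantity is the flux of $\nabla f_\ve$ through the sphere of radius $1+\ve$. So the mean of $\partial_rf_\ve((1+\ve)\omega)$ over $\omega\in\mathbb S^{n-1}$ tends to $1$. The mean of $\partial_rf_\ve((1-2\ve)\omega)$ is $0$, since $f_\ve$ is harmonic in $B(0,1-\ve)$. As $|\partial_rf_\ve|\le1$, the latter function is at most $1/2$ on at least a third of the sphere. Hence there are $\omega_\ve\in\mathbb S^{n-1}$ with
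\begin{equation}\label{e:two}
\partial_rf_\ve((1+\ve)\omega_\ve)\to1,\qquad\partial_rf_\ve((1-2\ve)\omega_\ve)\le1/2.
\end{equation}
After a rotation, $\omega_\ve=e_n$. Along a subsequence, the functions $\ve^{-1}(f_\ve(e_n+\ve x)-f_\ve(e_n))$ converge locally uniformly to a $1$-Lipschitz function $f$. We may also assume that the sets $\ve^{-1}(K_\ve-e_n)$ and their boundaries converge locally to
\[
K_\infty=\{x_n\le-1\}\cup\bigcup_{a\in N}\big(\overline B_{n-1}(a,1)\times[-1,0]\big)
\]
and its boundary. Here $N\subset\R^{n-1}$ is nonempty and $10$-separated. The function $f$ is harmonic off $\partial K_\infty$, and the gradients converge there. By \eqref{e:two},
\[
\partial_nf(e_n)=1,\qquad\partial_nf(-2e_n)\le1/2.
\]

The complement of $K_\infty$ is connected, and the harmonic function $\partial_nf\le1$ attains the value $1$ in it. So $\partial_nf=1$ there, and $|\nabla f|\le1$ forces $f=x_n+c$ outside $K_\infty$.

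The continuous function $u=f-x_n-c$ is harmonic in the interior of $K_\infty$ and vanishes on $\partial K_\infty$. It is therefore smooth, from the inside, up to the wall $\partial B_{n-1}(a,1)\times(-1,0)$ of a stud. On this wall $\nabla u$ is normal to the wall, and hence orthogonal to $e_n$. Consequently
\[
1\ge|\nabla f|^2=1+|\nabla u|^2
\]
there, and so $\nabla u=0$ on the wall. Since $u=0$ outside $K_\infty$, it follows that $u$ is harmonic across the wall. By analyticity, $u$ vanishes in the interior of $K_\infty$, which is connected. This contradicts $\partial_nf(-2e_n)\le1/2$.
\end{proof}

\section{Continuous graphs and topological dimension}\label{s:graphs}

We return to arbitrary codimension. We will use the Lov\'asz local lemma \cite{EL} in the following form. Suppose that each of finitely many events is independent of the collection of all but at most $N\ge1$ of the others, and has probability at most $1/(4N)$. Then with positive probability none of them occurs.

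\begin{proof}[Proof of Theorem \ref{t:link}]
Let $T=E\cup(\R^n\setminus O)$, let $Z$ be the support of $z$, and let $Z'$ be the convex hull of $Z$. Since $O$ is convex, $\dist(Z',\R^n\setminus O)\ge r$. Take $\delta\le10^{-5}r$. There is a simplicial cycle $z'$ within distance $\delta$ of $Z$ which is homologous to $z$ in $\R^n\setminus T$, and thus linked with $T$. Since $z$ bounds in $Z'$, we have $z'=\partial w$ for a simplicial chain $w$ supported within distance $\delta$ of $Z'$.

Apply the construction of Section \ref{s:deform} to $T$, with $h=\ve_0\min(\dist(\cdot,Z),r)$. Let $\cW$ be the finite family of cubes $Q\in\cP$ such that $Q$ contains the first vertex of a simplex of $w$ and $7Q$ meets $T$. We have $h=\ve_0r$ on $T$. So every $Q\in\cW$ satisfies
\[
4\delta\le\ve_0r/2.1\le\ell(Q)\le\ve_0r\quad\text{and}\quad35Q\subset O.
\]
In particular, no fixed simplex of $w$ meets $T$. By Lemma \ref{l:deform}(a), $w$ always uses a simplex from $\cS_\Phi$. Hence for every $\Phi$ one of the events $A_Q$, $Q\in\cW$, occurs.

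By Lemma \ref{l:deform}(c), each $A_Q$ is independent of the collection of all $A_{Q'}$ with $7Q'\cap7Q=\varnothing$. The local lemma therefore gives $Q\in\cW$ with $\Prob(A_Q)\gtrsim1$. By Lemma \ref{l:deform}(e) and Theorem \ref{t:main},
\[
r^d\lesssim p_T(7Q)\,\ell(Q)^d\lesssim\Gamma(T\cap35Q)=\Gamma(E\cap35Q).
\]
The cube $35Q$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:graph}]
Let $O=(0,L)^d\times\R^m$, let $a$ be the center of $[0,L]^d$, and let $z=\{a\}\times\partial[-s,s]^m$, where $s>\sup|f|+L$. The map $(x,y)\mapsto y-f(x)$ sends $O\setminus G$ to $\R^m\setminus\{0\}$, and it sends $z$ to a generator of $\widetilde H_{m-1}(\R^m\setminus\{0\})$. So $z$ does not bound in $O\setminus G$. Now apply Theorem \ref{t:link} with $r=L/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dim}]
By \eqref{e:content}, $\cH^{d+1}(E)=0$. So $E$ has topological dimension at most $d$, by Szpilrajn's theorem. Suppose that the dimension equals $d$.

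By Alexandroff's theorem \cite{Al}, the topological dimension of $E$ equals its cohomological dimension over $\Z$. Thus the \v Cech cohomology with compact supports $\check H^{d+1}_c$ vanishes on all relatively open subsets of $E$, while $\check H^d_c(W)\ne0$ for some relatively open $W\subset E$. Write $W$ as a union of sets $O\cap E$, with $O$ an open ball. By the Mayer--Vietoris sequence and the vanishing of $\check H^{d+1}_c$, the images of the groups $\check H^d_c(O\cap E)$ generate $\check H^d_c(W)$. So one of these groups is nonzero. Alexander duality in the corresponding ball gives
\[
\widetilde H_{m-1}(O\setminus E)\cong\check H^d_c(O\cap E)\ne0.
\]
Theorem \ref{t:link} now shows that $\Gamma(E)>0$, a contradiction.
\end{proof}

\end{document}
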